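\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{subsection}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\CO}{\mathcal O}\newcommand{\CR}{\mathcal R}
\newcommand{\CX}{\mathcal X}\newcommand{\CL}{\mathcal L}
\newcommand{\cD}{\mathcal D}\newcommand{\CF}{\mathcal F}
\newcommand{\CH}{\mathcal H}\newcommand{\CZ}{\mathcal Z}
\newcommand{\CS}{\mathcal S}\newcommand{\CU}{\mathcal U}
\newcommand{\CN}{\mathcal N}\newcommand{\LL}{\overline{\mathcal L}}
\newcommand{\fa}{\mathfrak a}\newcommand{\fd}{\mathfrak d}
\newcommand{\fl}{\mathfrak l}\newcommand{\fp}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}\newcommand{\ee}{\mathbf e}
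\newcommand{\ii}{\mathrm i}\newcommand{\dR}{\mathrm{dR}}
\newcommand{\bl}{\boldsymbol\lambda}\newcommand{\bk}{\boldsymbol\kappa}
\DeclareMathOperator{\Log}{Log}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Av}{Av}\DeclareMathOperator{\ch}{ch}

\begin{document}
\title{Modular Heights of Unitary Shimura Varieties\\ in the Arakelov Class Group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The modular height of a unitary Shimura variety is the degree of a class in the Arakelov class group of a totally real field $F\ne\QQ$. We determine this class up to torsion, for every CM extension $E/F$ and every Hermitian lattice. The answer involves vector-valued derivatives of Hecke $L$-functions, built from Shintani cones. Taking degrees recovers the formula of Z.~Guo and removes its hypotheses on $E/F$ and on the lattice.
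\end{abstract}

\tableofcontents

\section{Introduction}

This paper refines the modular height formula of Guo \cite{Guo1,Guo2,Guo3}. That formula computes one real number, the degree of a metrized line bundle on the arithmetic base curve. We compute the metrized line bundle. This requires separating the real places of the base field, and also separating the primes above each rational prime.

\subsection{Modular height as an Arakelov class}

Let $F$ be totally real of degree $d\ge2$, with embeddings $\iota_1,\dots,\iota_d$. Let $E/F$ be a CM extension with quadratic character $\eta$. Let $(V,q)$ be a Hermitian space over $E$ of dimension $k=n+1\ge1$, of signature $(n,1)$ at $\iota_1$ and positive definite elsewhere. Let $\Lambda\subset V$ be \emph{any} $\CO_E$-lattice, and let $\det\Lambda$ be the fractional ideal of $F$ generated by its Gram determinants.

A neat level $U$ stabilizing $\Lambda$ gives a projective unitary Shimura variety $X$ over $E$. Its tautological bundle $L$ has the metric $\|s\|^2=-q(s)$. A finite cover of $X$ carries abelian schemes $A_0$ and $A_\Lambda$, and on an integral model we extend $L$ by
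\begin{equation}\label{Ldef}
 \CL_\Lambda^{-1}=\operatorname{im}\Bigl(\Hom_{\CO_E}\bigl(H_1^\dR(A_0),H_1^\dR(A_\Lambda)\bigr)\to\Hom(\Fil A_0,\Lie A_\Lambda)\Bigr).
\end{equation}
Details are in Section~\ref{models}. For Guo's lattices this is his Hodge bundle.

Put $\Log x=(\log|\iota_ix|)_i\in\RR^d$ and
\[
 \CR=\QQ\cdot\Log F^\times,\qquad \CR_0=\QQ\cdot\Log\CO_F^\times .
\]
Each finite place $v$ gives a map $\ord_v:\CR\to\QQ$. We denote its kernel by $\CR^v$, so that $\CR_0=\bigcap_v\CR^v$. A fractional ideal $\fa$ defines $\Log\fa\in\CR/\CR_0$. We identify
\[
 \widehat{\mathrm{Pic}}(\CO_F)_\QQ=\RR^d/\CR_0
\]
by sending a metrized module with generator $e$ to $(-\log\|e\|_i)_i$. The arithmetic degree is then the sum of the coordinates. Let
\[
 \mathbf h(\Lambda)\in\RR^d/\CR_0
\]
be the direct image of $\LL_\Lambda^{\,n+1}$, divided by $\deg(L^n)$. Its degree is the modular height $h_{\LL}(X)$.

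We next define the analytic side. Choose a Shintani domain $D\subset\RR_{>0}^d$ for the group $\CU$ of totally positive units. Choose representatives $\mathfrak b$ of the narrow ideal classes and lifts $\Log\mathfrak b\in\CR$. For $\fa=r\mathfrak b$ with $r\in D$, lift $\Log\fa$ to $\Log r+\Log\mathfrak b$. For $\chi=\eta^j$, regarded as a primitive character, put
\[
 \mathbf L'(s,\chi)=-\sum_{\fa\subset\CO_F}\chi(\fa)N\fa^{-s}\Log\fa .
\]
Its coordinates add up to the derivative of the finite $L$-function $L_f(s,\chi)$. By Lemma~\ref{data} it is regular at $s=1-j$, and its value there modulo $\CR_0$ is independent of the choices. With $H_m=\sum_{a=1}^m1/a$ and $\mathbf 1=(1,\dots,1)$, set
\[
 \bl_j=-2\,\frac{\mathbf L'(1-j,\eta^j)}{L_f(1-j,\eta^j)}-H_{j-1}\mathbf 1\in\RR^d/\CR_0 .
\]

\begin{theorem}\label{main}
For every CM extension $E/F$ with $F\ne\QQ$, every $n\ge0$ and every lattice $\Lambda$,
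\[
 \mathbf h(\Lambda)=\bl_1+\dots+\bl_{n+1}+\Log\det\Lambda\qquad\text{in }\widehat{\mathrm{Pic}}(\CO_F)_\QQ .
\]
\end{theorem}

Adding the coordinates and using the functional equation gives the following. Here $\gamma$ is Euler's constant and $d_{E/F}$ is the norm of the relative discriminant.

\begin{corollary}\label{degree}
In the same generality,
\begin{align*}
 h_{\LL}(X)={}&2\sum_{j=1}^{n+1}\frac{L_f'(j,\eta^j)}{L_f(j,\eta^j)}+2(n+1)\log|d_F|+2\Bigl(\Bigl\lfloor\frac n2\Bigr\rfloor+1\Bigr)\log d_{E/F}\\
 &+\log N(\det\Lambda)+d\bigl((n+1)H_n-n-2(n+1)(\gamma+\log2\pi)\bigr).
\end{align*}
\end{corollary}

The closest earlier result is \cite[Theorem~1.1]{Guo3}. It is proved under \cite[Assumption~2.4]{Guo2}, which requires the following:
\begin{itemize}
\item $E$ is Galois over $\QQ$ or contains an imaginary quadratic field;
\item the places above $2$ split in $E$, and the places ramified over $\QQ$ are unramified in $E$;
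\item $\Lambda$ is self-dual at the unramified places, and modular or almost modular at the others.
\end{itemize}
In that case $N(\det\Lambda)=d_{E/F}^{\lceil n/2\rceil}$, and Corollary~\ref{degree} becomes Guo's formula. Theorem~\ref{main} replaces this one equation by $d$ equations whose only ambiguity is a rational power of a global unit. In particular, it detects a twist of $\CL_\Lambda$ by a nontrivial fractional ideal of $F$ of norm one, which the degree cannot see.

Other numerical formulas are due to Yuan \cite{Yuan} for quaternionic Shimura curves, and to Bruinier--Howard \cite{BH} for unitary groups over $\QQ$. For $n=0$, Corollary~\ref{degree} is a form of the averaged Colmez formula \cite{AGHM,YZ}; see also \cite{Guo4}. The idea of splitting $L_f'(0,\chi)$ into $d$ pieces is Yoshida's \cite{Yos}, and the normalization modulo units is Kashio's \cite{Kas}. The case $n=0$ of Theorem~\ref{main} is a period relation of the kind Yoshida conjectured, with the algebraic factor determined up to a root of a unit.

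Our proof uses none of these height formulas. As in \cite{Guo3}, the case $F=\QQ$ is not treated.

\subsection{Theorem of the arithmetic Chern classes}

Each $\bl_j$ has its own geometric meaning. The bundle $\CL_\Lambda^{-1}$ is a quotient of a de Rham bundle $\cD_\Lambda$ of rank $n+1$. Give the kernel $\CF_\Lambda$ its Hodge metric, and define classes $\hat c_j=\hat c_j(\Lambda)$ by
\[
 1+\hat c_1+\dots+\hat c_k=\hat c(\overline\CF_\Lambda)\,(1-\LL_\Lambda).
\]
Write $\langle\alpha\rangle\in\RR^d/\CR_0$ for the direct image of a class of top degree, divided by $\deg(L^n)$.

\begin{theorem}\label{chern}
We have $-\langle\hat c_1\LL^n\rangle=\bl_1+\Log\det\Lambda$, and $-\langle\hat c_j\LL^{k-j}\rangle=\bl_j$ for $2\le j\le k$.
\end{theorem}

On taking degrees, these identities have the shape predicted by Maillot--R\"ossler \cite{MR}.

\subsection{Idea of proof}

\subsubsection*{Reduction to one lattice for each prime}
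Section~\ref{sec2} shows that the classes in Theorem~\ref{chern} are independent of $V$ and $\Lambda$, apart from the term $\Log\det\Lambda$. So at each place $v$ we may choose a convenient lattice.

\subsubsection*{Derivative series and Borcherds products}
Following \cite{BKY,AGHM}, we map $X$ to an orthogonal Shimura variety over $\QQ$ and restrict Borcherds products. We integrate them by Kudla's method \cite{Kud}, but at one real place. This calls for a preimage under the lowering operator that the usual incoherent Eisenstein series does not supply; a related problem is studied in \cite{BLY}. Section~\ref{sec3} constructs it. The kernel is modelled on Eisenstein cocycles \cite{Scz,BCG,Bra}, and the smoothing is that of Cassou-Nogu\`es \cite{CN}.

\subsubsection*{The comparison}
A special vector whose norm has the least possible valuation at $v$ gives a section of $\CF_\Lambda$ with no zero above $v$. Section~\ref{sec4} uses this to compute the corresponding local terms, even under wild ramification. In Section~\ref{sec5} the discrepancies at $v$ are assembled into a series, which is shown to be a Hilbert modular form. An Atkin--Lehner type argument then forces its constant term to vanish.

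\section{Hodge bundles of Hermitian lattices}\label{sec2}

We define the integral models, and then vary first the lattice and afterwards the Hermitian space.

\subsection{Integral models}\label{models}

The representation $V$ defines a filtered bundle $V_\dR$ on $X$ of weight zero. It is polarized by $[x,x']=\tr_{E/\QQ}\langle x,x'\rangle$, the bilinear form of $Q=\tr_{F/\QQ}q$. We have $L=\Fil^1$ and $L^{-1}=\mathrm{gr}^{-1}$. The field $E$ acts on $\mathrm{gr}^{-1}$ through a map $\sigma:E\to\CO_X$ which is the structure map on $F$.

At a complex place above $\iota_i$, these data are the ones attached to the Hermitian space that has the same finite adelic points and is indefinite at $\iota_i$ \cite[Chapters II--III]{Mil}. Call this complex fiber $X_i$. For functions on the $X_i$, let $\Av\in\RR^d$ be the vector of mean values with respect to $c_1(L)^n$.

Fix an auxiliary CM type. By \cite{RSZ}, a finite cover of $X$ carries abelian schemes $A_0,A_\Lambda$ with $\CO_E$-action, where $A_0$ has that CM type and $\Hom_{\CO_E}(H_1(A_0),H_1(A_\Lambda))$ is the lattice defined by $\widehat\Lambda$. Some embedding of $E$ does not occur in $\Lie A_\Lambda$, so there is no toric degeneration.

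By \cite{dJ}, both abelian schemes therefore extend to a regular projective flat $\CO_E$-scheme $\CX$, with $\CX_E\to X$ generically finite of constant degree. Put
\[
 \CH_\Lambda=\Hom_{\CO_E}\bigl(H_1^\dR(A_0),H_1^\dR(A_\Lambda)\bigr),\qquad
 \cD_\Lambda=\CH_\Lambda\otimes_{\CO_E\otimes\CO_\CX,\sigma}\CO_\CX .
\]
These are locally free over $\CO_E\otimes\CO_\CX$ and over $\CO_\CX$ respectively. We may assume that the image \eqref{Ldef} is invertible, so that there is an exact sequence of vector bundles
\[
 0\to\CF_\Lambda\to\cD_\Lambda\to\CL_\Lambda^{-1}\to0 .
\]
In the notation of \cite[Section~3.3]{Guo3}, the image \eqref{Ldef} at a ramified place is $\Hom(\Fil Y,\mathcal I_A)$. The double dual taken there changes nothing, because the isomorphism in the first lemma of that subsection factors through $\mathcal I_A$.

All intersection numbers and degrees are divided by the degree of $L^n$ on $\CX_E$. We may therefore shrink $U$, enlarge the field of constants and alter $\CX$ freely. Write $\langle\alpha\,|\,Z\rangle\in\RR^d/\CR_0$ for the normalized height of a divisor $Z$, as in \cite{BGS}. If $\alpha$ has curvature $c_1(L)^n$ and $s$ is a rational section of $\CL^c$ whose norm descends to the $X_i$, then
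\begin{equation}\label{heightformula}
 c\,\langle\alpha\LL\rangle=\langle\alpha\,|\operatorname{div}s\rangle-\Av\log\|s\|^2 .
\end{equation}

\begin{lemma}\label{flat}
For $j\ge1$, the class $\hat c_j$ has zero curvature and is numerically trivial on every closed fiber.
\end{lemma}

\begin{proof}
The curvature is an invariant form on the ball. On the compact dual it corresponds to a Chern class of a trivial bundle, so it is zero.

In characteristic $p$, let $\mathbb D_\psi\subset H_1^\dR(A_\Lambda)$ be the generalized eigenspace of $\psi:\CO_E\to\overline{\mathbb F}_p$. The graded pieces of the conjugate filtration on $\mathbb D_{\psi^p}$ are the Frobenius pullbacks of those of the Hodge filtration on $\mathbb D_\psi$. Hence $\ch_j(\mathbb D_{\psi^p})=p^j\ch_j(\mathbb D_\psi)$. Iterating gives $\ch_j(\mathbb D_\psi)=0$; compare \cite{EV}. If $\psi$ is the reduction of $\sigma$, then $\mathbb D_\psi$ is a successive extension of copies of $\cD_\Lambda$, up to a constant line.
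\end{proof}

\subsection{Change of lattice}

\begin{lemma}\label{lattice}
Suppose $\Lambda/\Lambda'\cong\CO_E/\fP$ for a prime $\fP$. The determinant of $\cD_{\Lambda'}\to\cD_\Lambda$ has divisor $\sigma(\fP)$. For $j\ge2$ and every class $\alpha$ of complementary degree, $\langle\hat c_j(\Lambda)\alpha\rangle=\langle\hat c_j(\Lambda')\alpha\rangle$.
\end{lemma}

\begin{proof}
Work over a completion of the ring of constants at which $\sigma$ induces $\fP\mid p$; at the other completions the map is an isomorphism. Let $G$ be the kernel of $A_{\Lambda'}\to A_\Lambda$. The cokernel on de Rham homology is given by the Dieudonn\'e crystal of $G$. It is locally free of rank one over $\CO_E/\fP\otimes\CO_\CX$; see \cite[Section~4.3]{BBM}.

Let $M$ be its eigenspace for the reduction $\psi$ of $\sigma$. This is a line bundle on $\{p=0\}$. The cokernel of $\cD_{\Lambda'}\to\cD_\Lambda$ is the restriction of $M$ to the principal divisor $\sigma(\fP)$. This proves the first assertion. It also shows that the localized Chern character of the map is a rational multiple of $[p=0]\exp c_1(M)$.

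By the Hodge filtration, $[p=0]\exp c_1(M)$ is the sum of the localized Chern characters of two complexes. They are the $\psi$-parts of the co-Lie complex of $G^\vee$ and of the Lie complex of $G$. Raynaud's equations \cite[Theorem~1.4.1]{Ray} identify them with
\[
 [\CN'^{\otimes p}\xrightarrow{a}\CN],\qquad[\CN\xrightarrow{b}\CN'^{\otimes p}],\qquad ba=p\cdot\text{unit}.
\]
Here $\CN,\CN'$ are eigenlines in $\CO_{G^\vee}$, so they are torsion on the generic fiber. The sum is therefore $[p=0]\exp(p\,c_1(\CN'))$. Its product with a class on $\CX$ is an intersection number on the generic fiber. So its components of degree at least two pair to zero with every class.

The difference of the arithmetic Chern characters for $\Lambda$ and $\Lambda'$ is the localized character, since the Bott--Chern terms agree. By Newton's identities, $\hat c_j(\Lambda)-\hat c_j(\Lambda')$ is a multiple of its component of degree $j$, plus products of vertical classes with classes as in Lemma~\ref{flat}. These products also pair to zero.
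\end{proof}

\subsection{Change of Hermitian space}

\begin{proposition}\label{stable}
Put $\mathbf c_1=-\langle\hat c_1\LL^n\rangle-\Log\det\Lambda$ and $\mathbf c_j=-\langle\hat c_j\LL^{k-j}\rangle$ for $2\le j\le k$. Then $\mathbf c_j$ is independent of $\Lambda$, $V$ and $k$.
\end{proposition}

\begin{proof}
Two bundles $\LL_\Lambda,\LL_{\Lambda'}$ differ by a vertical divisor. So Lemmas~\ref{flat} and~\ref{lattice} give independence of $\Lambda$.

Let $j\le n$. For $N\in\mathrm{Pic}(X)$, choose any metrized extension and put $I(N)=-\langle\hat c_j\LL^{n-j}\overline\CN\rangle$. When $j=1$, subtract $\Log\det\Lambda$ times the normalized degree of $N$. By the same two lemmas, $I(N)$ is independent of the extension and of $\Lambda$. A Hecke translation replaces $\Lambda$ by a lattice with the same determinant. Hence $I(TN)=\deg(T)I(N)$ for every Hecke operator $T$.

The Hecke algebra acts semisimply on the cohomology of $X_1$, and the eigenspace of the degree character consists of invariant forms. Thus some rational $T$ of degree one kills $H^1$ and projects $H^2$ onto $\QQ c_1(L)$. Then $T^2N\in\QQ L$ in $\mathrm{Pic}(X)_\QQ$. So $I(N)$ is $I(L)=\mathbf c_j$ times the normalized degree of $N$.

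Apply this to the special divisor of a totally positive vector $y$, with $\Lambda=\Lambda'\oplus\CO_Ey$. On that divisor $\LL_\Lambda=\LL_{\Lambda'}$ and $\overline\CF_\Lambda=\overline\CF_{\Lambda'}\oplus\CO y$, with $\|y\|^2=q(y)$. We obtain $\mathbf c_j(y^\perp)=\mathbf c_j(V)$. Finally, any two of our spaces of equal dimension are orthogonal complements of totally positive vectors in a common space, because Hermitian spaces are classified by determinant and signature.
\end{proof}

\subsection{The lattice used at a given place}\label{choice}

We must prove $\mathbf c_k=\bl_k$. Fix $k$ and a finite place $v$, with prime ideal $\fp\mid p$. Let $\fd_F,\fd_E,\fd_{E/F}$ be the differents. Let $\mathfrak f$ be the conductor of $\chi=\eta^k$, and put
\[
 \delta=-v(\fd_F\mathfrak f).
\]
Choose $V^\diamond$ of even dimension $k$ or $k+1$, with our signature, hyperbolic at all places above $p$. Choose $\Lambda^\diamond\subset V^\diamond$ so that $\Lambda_p^\diamond$ is an orthogonal sum of planes $\CO_Ee\oplus\fd_E^{-1}e'$, with $e,e'$ isotropic and $\langle e,e'\rangle=1$. It is self-dual for $[\ ,\ ]$, and $q(\Lambda_p^\diamond)=\fd_{F,p}^{-1}$.

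For even $k$ put $K=0$. For odd $k$ put $K=Ey_0$, where $y_0\in\Lambda^\diamond$ is totally positive and $q(y_0)$ generates $\fd_F^{-1}$ at $p$. From now on $V=K^\perp$, and $\Lambda$ is the projection of $\Lambda^\diamond$ to $V$.

The dual of $\Lambda_p$ for $[\ ,\ ]$ is $\Lambda_p^*=\Lambda_p^\diamond\cap V_p$. For odd $k$, the module $\Lambda_p/\Lambda_p^*$ is anti-isometric to the $p$-part of $\fd_{E/F}^{-1}y_0/\CO_Ey_0$. In all cases $q(\Lambda_v)\subset\fp^\delta$, and $\Lambda_v$ is self-dual exactly when $\chi_v$ is unramified. If $k=1$, then $v(\det\Lambda)=\delta$.

\section{Derivative series at one real place}\label{sec3}

We construct an elliptic modular form for each real place, compute its Fourier expansion, and use it to integrate Borcherds lifts. Write $\ii=\sqrt{-1}$, $\ee(x)=e^{2\pi\ii x}$ and $y=\operatorname{Im}\tau$. Let $\mathsf L=-2\ii y^2\partial_{\bar\tau}$ be the lowering operator. On $\CC^d\supset F$ put $x\cdot x'=\sum x_ix_i'$ and $N(x)=\prod x_i$.

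\subsection{Construction of the series}

Take for $D$ a union of representatives of the cones in a $\CU$-stable rational simplicial fan. For a $d$-dimensional cone with primitive generators $w_1,\dots,w_d\in\CO_F$, write $r=\sum r^{(j)}w_j$ and $x_{(j)}=x\cdot w_j$.

Let $\phi$ be a $\CU$-invariant Schwartz function on $\mathbb A_{F,f}^2$ with $\phi(-x)=(-1)^{dk}\phi(x)$. Normalize its partial Fourier transform $\beta$ by the Poisson formula
\[
 \sum_{b\in F}\phi(a,b)G(b)=\frac{\Gamma(k)^d}{(-2\pi\ii)^{dk}}\sum_{r\in F}\beta(a,r)\int_{\RR^d}G(\nu)\ee(-r\cdot\nu)\,d\nu .
\]
Call $\phi$ \emph{admissible} if, for all cones, all $j$ and all $a,b,r\in F$,
\begin{equation}\label{adm}
 \phi(a,b)=0\ \text{ if }a_{(j)}=b_{(j)}=0,\qquad \beta(a,r)=0\ \text{ if }r^{(j)}=0 .
\end{equation}
For $t\gg0$, sum over $a\in F^\times/\CU$ with $r=t/a$ to define
\[
 E_t=\sum\beta(a,r)\sgn N(a)\,N(r)^{k-1},\qquad
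 \bk_t=\sum\beta(a,r)\sgn N(a)\,N(r)^{k-1}\Log(r/a).
\]
Let $\zeta$ and $\mathbf Z$ be the values at $s=1-k$ of
\[
 \sum_{r\in D}\beta(0,r)N(r)^{-s},\qquad\sum_{r\in D}\beta(0,r)N(r)^{-s}\Log r .
\]
The proof below shows that both series are entire when $\phi$ is admissible.

\begin{theorem}\label{series}
For admissible $\phi$ there is a smooth function $\Phi(\tau,\phi)=(\Phi_i)_i$, linear in $\phi$, with the following properties.
\begin{enumerate}
\item It is $O((y+y^{-1})^A)$ on vertical strips, for some $A$. If $g\in\SL_2(\ZZ)$ and $\phi(\cdot\,g)$ is admissible, then $\Phi(g\tau,\phi(\cdot\,g))=j(g,\tau)^{dk}\Phi(\tau,\phi)$. The same holds for $\zeta+\sum_{t\gg0}E_t\ee(\tau\tr t)$.
\item With $x=a\tau+b$, the function $\mathsf L\Phi_i$ is the value at $s=0$ of
\[
 \sum_{(a,b)\in F^2/\CU}\phi(a,b)\,\frac{yx_i}{\bar x_i}\,\frac{y^{ds}}{N(x)^k|N(x)|^{2s}} .
\]
\item Suppose $\beta$ is $\QQ$-valued, and write $\Phi=\sum\mathbf a_m(y)\ee(m\tau)$. As $y\to\infty$,
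\[
 \mathbf a_0(y)=\zeta\bigl(\log(4\pi e^\gamma y)-H_{k-1}\bigr)\mathbf 1+2\mathbf Z+o(1).
\]
For $m>0$, $\mathbf a_m(y)$ tends to a limit congruent to $\sum_{t\gg0,\,\tr t=m}\bk_t$ modulo $\CR_0$.
\end{enumerate}
\end{theorem}

\begin{proof}
\textbf{Step 1.} We define a closed form on $[0,1]\times\RR_{>0}^d$, with coordinates $(\epsilon,\xi)$. On each cone put
\[
 P=\epsilon\operatorname{diag}(\xi_i^2)+(1-\epsilon)\sum_j(\xi^{(j)})^2w_jw_j^t,\qquad z=\frac{\pi P\bar x}{y},
\]
\[
 \vartheta_x=\Gamma(k)^{-d}N(z)^{k-1}e^{-z\cdot x}\,dz_1\wedge\dots\wedge dz_d\qquad(x\in\CC^d).
\]
The matrices $P$ agree on common faces. The form $\vartheta_x$ is the pullback of a holomorphic form of top degree, so it is closed. It satisfies $u^*\vartheta_x=\vartheta_{ux}$ for $u\in\CU$.

For $x=a\tau+b$ we have $\mathsf Lz=-\pi Px$. By Cartan's formula $\mathsf L\vartheta_x=d\vartheta_x'$, where $\vartheta_x'$ is obtained by contracting with $-\pi Px$ before pulling back. Put $l=2\log\xi_i$. On $\epsilon=1$,
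\begin{equation}\label{diag}
 dl\wedge\vartheta_x'=-\frac{yx_i}{\bar x_i}\vartheta_x,\qquad
 \int_{\RR_{>0}^d}\prod_j\xi_j^{2s_j}\,\vartheta_x=\prod_j\frac{\Gamma(k+s_j)}{\Gamma(k)\,x_j^k}\Bigl(\frac y{\pi|x_j|^2}\Bigr)^{s_j}.
\end{equation}

\textbf{Step 2.} We sum these forms. For $Y\in\RR^d$ put $\Theta_{a,Y}=\sum_b\phi(a,b)\vartheta_{a\tau+b+\ii Y}$. Put $\Theta_a=\Theta_{a,0}$ and $\Theta=\sum_a\Theta_a$, and define $\Theta'$ in the same way from $\vartheta'$.

Fix a cone and suppose $a_{(j)}Y_{(j)}\ge0$ for all $j$. The quadratic form $P$ is comparable to $\sum\alpha_jw_jw_j^t$, where $\alpha_j=(\xi^{(j)})^2+\epsilon|\xi|^2$. The first condition in \eqref{adm} gives exponential decay of $\Theta_{a,Y}$ in $\sum\alpha_j$, up to powers of $\alpha_j^{\pm1}$. After Poisson summation, the term of index $r$ is a factor of polynomial size times
\[
 \exp\bigl(-\pi P[ya+Y]/y-\pi yP^{-1}[r]\bigr).
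\]
So the second condition gives exponential decay in $\sum\alpha_j^{-1}$ and in $|a|+|Y|$.

Take the geometric mean of the two bounds, and put $M=2+y+y^{-1}$. On a vertical strip, the coefficients of $\Theta_{a,Y}$ are bounded by
\[
 M^A\exp\Bigl(-M^{-A}\bigl(|a|+|Y|+\textstyle\sum_j(\alpha_j+\alpha_j^{-1})\bigr)\Bigr).
\]
The same holds for their derivatives and for the primed forms. All these forms therefore vanish to infinite order on the walls in $\epsilon=0$, and decay rapidly as $|\xi|\to0,\infty$.

Put $D_\epsilon=\{\epsilon\}\times D$. For a $\CU$-invariant form $\Omega$ with this decay, the side faces cancel in Stokes' theorem, so
\begin{equation}\label{stokes}
 \int_{[0,1]\times D}d\Omega=\int_{D_1}\Omega-\int_{D_0}\Omega .
\end{equation}

\textbf{Step 3.} Define
\[
 \Phi_i=\int_{D_0}l\,\Theta+\int_{[0,1]\times D}dl\wedge\Theta .
\]
Under $\tau\mapsto g\tau$, after reindexing the sum, $x$ is divided by $j(g,\tau)$ and $z$ is multiplied by it. Together with Step~2 this proves (1) for $\Phi$ and for $\int_{D_0}\Theta$.

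Integration by parts gives $\int_{D_0}l\,d\Theta'=-\int_{D_0}dl\wedge\Theta'$. Applying \eqref{stokes} to $dl\wedge\Theta'$, we find $\mathsf L\Phi_i=-\int_{D_1}dl\wedge\Theta'$. Insert $N(\xi)^{2s}$, unfold for large $\operatorname{Re}s$, and use \eqref{diag}. This proves (2).

\textbf{Step 4.} We integrate the Fourier terms. Take real $a,r\ne0$, an integer $m\ge1$, and $x=\nu+\ii ay$. Put
\[
 I(s)=\int_0^\infty\!\!\int_\RR\Bigl(\frac{\pi u\bar x}y\Bigr)^me^{-\pi u|x|^2/y}\,\ee(-r\nu)\,(ua^2)^s\,d\nu\,\frac{du}u .
\]
This is entire in $s$. The classical Fourier transform of $x^{-m-s}\bar x^{-s}$ gives
\[
 I(s)=(-2\pi\ii)^m\sgn(a)\,r^{m-1}e^{-2\pi yar}\bigl(1_{ar>0}+s\,(1_{ar>0}\log|ar|+J(yar))+O(s^2)\bigr),
\]
where
\[
 J(u)=\begin{cases}\int_0^\infty((1+w)^{m-1}-1)e^{-4\pi uw}\,dw/w,&u>0,\\ \int_1^\infty(1-w)^{m-1}e^{4\pi uw}\,dw/w,&u<0.\end{cases}
\]
Note that $|J(u)|$ decreases to zero as $|u|$ grows.

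On a cone $C$ in $\epsilon=0$, expand $N(z)^{k-1}$ in the coordinates $z^{(j)}$. Each Fourier term becomes a sum of products of integrals $I(0)$. If all $(ya+Y)_{(j)}$ are nonzero, this gives
\begin{equation}\label{cone}
 \int_C\Theta_{a,Y}=\sum_r\beta(a,r)N(r)^{k-1}\prod_j\frac{\sgn r^{(j)}+\sgn(ya+Y)_{(j)}}2\,\ee\bigl(r\cdot(a\tau+\ii Y)\bigr).
\end{equation}
For a sufficiently divisible integer $B$, this is a rational function of the variables $T_j=\ee(\pm(a\tau+\ii Y)_{(j)}/B)$, with signs chosen so that $|T_j|<1$. Its numerator is divisible by $T_1\cdots T_d$, and has rational coefficients if $\beta$ is rational. Its denominator is a product of factors $1-T_j^{B^2}$.

If $a_{(j)}=0$, the first condition in \eqref{adm} says that $\beta(a,\cdot)$ has mean zero in the direction $w_j$. There is then no pole at $T_j=1$. This is clear without the factor $N(r)^{k-1}$, and that factor acts by a differential operator. We may thus let $Y\to0$. For rational $\beta$ we conclude that
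\[
 G_a=\int_{D_0}\Theta_a
\]
is a series in fractional powers of $\ee(\tau)$, with rational coefficients and of order at least a positive constant times $|a|$.

For $a=0$ and $Y\in\RR_{\ge0}^d\setminus\{0\}$, formula \eqref{cone} reads
\begin{equation}\label{gen}
 \int_{D_0}\Theta_{0,Y}=\sum_{r\in D}\beta(0,r)N(r)^{k-1}e^{-2\pi r\cdot Y}.
\end{equation}
This function is smooth up to $Y=0$ and rapidly decreasing. By Mellin transform, the series $\sum_D\beta(0,r)N(r)^{k-1}\prod r_i^{-s_i}$ is entire in $(s_i)$. At the origin its value is $G_0=\zeta$ and its gradient is $-\mathbf Z$.

\textbf{Step 5.} We rewrite $\Phi_i$. Let $e_i$ be the $i$-th basis vector. Let $\mathrm{FP}\int$ denote the constant term at $s=0$ of the integral against $u^s\,du/u$. Put
\[
 \Omega=l\,\Theta+2\sum_{a\ne0}\log|a_i|\,\Theta_a+2\,\mathrm{FP}\!\int_0^\infty\Theta_{0,ue_i}.
\]
Pullback by a unit $\varepsilon$ adds $2\log\varepsilon_i\cdot\Theta$ to the first term, and subtracts the same form from the sum of the other two. So $\Omega$ is invariant, and $d\Omega=dl\wedge\Theta$. By \eqref{stokes},
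\begin{equation}\label{split}
 \Phi_i=\int_{D_1}\Omega-2\sum_{a\ne0}\log|a_i|\,G_a-2\,\mathrm{FP}\!\int_0^\infty\!\int_{D_0}\Theta_{0,ue_i}.
\end{equation}

The terms $a\ne0$ in the first integral unfold to $\sum_{a\in F^\times/\CU}\int_{\RR_{>0}^d}\log(\xi_i^2a_i^2)\,\Theta_a$. By Step~4 and dominated convergence, the coefficient of $\ee(m\tau)$ in this sum tends to
\[
 \sum_{t\gg0,\ \tr t=m}\ \sum_{a\in F^\times/\CU}\beta(a,r)\sgn N(a)\,N(r)^{k-1}\log t_i,\qquad r=t/a .
\]
In the same way, \eqref{stokes} and unfolding give
\[
 \sum_{\varepsilon\in\CU}G_{\varepsilon a}=\sum_{r:\,ar\gg0}\beta(a,r)\sgn N(a)\,N(r)^{k-1}\ee(\tau\,a\cdot r).
\]
This identifies $\int_{D_0}\Theta$ with the series in (1). Each Fourier coefficient involves only finitely many $G_a$, and their coefficients are rational. So modulo $\CR_0$ we may treat $\Log a$ as constant on $\CU$-orbits. Since $\Log t-2\Log a=\Log(r/a)$, we get (3) for $m>0$.

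\textbf{Step 6.} It remains to compute the terms $a=0$. By \eqref{gen}, the last term of \eqref{split} is $2(\gamma+\log2\pi)\zeta+2Z_i$.

In the first term, insert $N(\xi)^{2s}$ and unfold over $b$. After pairing $b$ with $-b$, formula \eqref{diag} gives $\int_{D_1}N(\xi)^{2s}\Theta_0$ times
\[
 \log\frac y\pi+\frac{\Gamma'}\Gamma(k+s)+\sum_\pm\mathrm{FP}\!\int_0^\infty(1\pm\ii u)^{-k}(1+u^2)^{-s}.
\]
Here the two occurrences of $\log|b_i|$ have cancelled. At $s=0$ we have $\int_{D_1}\Theta_0=\zeta$ by \eqref{stokes}. The beta integral shows that the two finite parts add up to $-2\gamma-2\Gamma'(k)/\Gamma(k)$. As $\Gamma'(k)/\Gamma(k)=H_{k-1}-\gamma$, the total is the stated constant term.
\end{proof}

\subsection{Choice of Schwartz functions}\label{schwartz}

Choose ideles $h$ representing the narrow class group, with $h_v=1$. Choose primes $\fl,\fl'$ of $F$ of degree one, above distinct large rational primes $\ell,\ell'$, with $\fl$ inert in $E$. Here ``large'' means three things:
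\begin{itemize}
\item $\ell,\ell'$ are prime to $2p$ and to the discriminant of $E$;
\item $\Lambda$ is self-dual above $\ell\ell'$, and each $h$ is trivial there;
\item $q(y_0)$, the generators $w_j$ of the cones in $D$, and their dual bases are units above $\ell\ell'$.
\end{itemize}

Let $\rho$ be the Weil representation of $\SL_2(\mathbb A_{F,f})$ attached to $V$. Put
\[
 \CS=\CC[\Lambda_p/\Lambda_p^*]\otimes S(V\otimes\mathbb A_f^{p\ell\ell'}).
\]
The elements of $\SL_2(F)$ that are integral at $p$ act on $\CS$. For $\varphi\in\CS$, choose a finite set $\Sigma$ of places not dividing $\ell\ell'$, outside which $\varphi$ is the characteristic function of a self-dual lattice. We include $v$ in $\Sigma$ only if $\chi_v$ is ramified.

Define a function $\phi^\circ$ on $\mathbb A_{F,f}^2$ as a constant times the product of the following factors.
\begin{itemize}
\item At $\Sigma$, the function supported on primitive vectors with $(0,1)g\mapsto\rho(g)\varphi_\Sigma(0)$ for $g\in\SL_2(\CO_\Sigma)$.
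\item At $\fl$, the function $1_{\fl\oplus\CO}-\ell\,1_{\fl\oplus\fl}$.
\item At $\fl'$, the characteristic function of $\fl'^{-1}\CO^2\setminus\CO^2$.
\item Elsewhere, $1_{\CO^2}$.
\end{itemize}
Put $\phi=\sum_h\chi(h)|h|^k\phi^\circ(h\,\cdot)$. Then Theorem~\ref{series}(2) is the diagonal restriction of the Eisenstein series of the section
\[
 \Psi_s(g)=2^d\int_{\mathbb A_{F,f}^\times}\phi^\circ((0,x)g)\chi(x)|x|^{k+2s}\,d^\times x .
\]
We fix the constant in $\phi^\circ$ so that $\Psi_0(g)=\rho(g)\varphi(0)\cdot\Psi_{\ell\ell'}(g)$ with $\Psi_{\ell\ell'}(1)=1$. The factor $\Psi_{\ell\ell'}$ is spherical away from $\fl$. At $\fl$ it is Iwahori-invariant, with value $(1-\ell)/((-\ell)^k-\ell)$ at the Weyl element.

For $k\ge2$, vertex lattices of types $0$ and $2$ in $V_\fl$ give sections with values $1$ and $\ell^{-2}$ at the Weyl element. Hence $\Psi_{\ell\ell'}(g)=\rho(g)\varphi_{\ell\ell'}(0)$ for a rational combination $\varphi_{\ell\ell'}$ of characteristic functions of two such lattices. For $k=1$, let $\varphi_{\ell\ell'}$ be the characteristic function of the self-dual lattice. In both cases it is $\Gamma_0(\ell)$-invariant and equals $1$ at $0$. Elements of $\CS$ are always extended by this function.

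Call a family $(r_t)_{t\gg0}$ of linear forms on $\CS$ \emph{regular} if:
\begin{itemize}
\item[(R1)] $r_t(\rho(n(b))\varphi)=\ee(-\tr bt)\,r_t(\varphi)$ for $b\in F$ integral above $p\ell\ell'$;
\item[(R2)] $r_t(\varphi(a\,\cdot))=r_{a^2t}(\varphi)$ for all $a\in F^\times$ in a fixed neighborhood of $1$ above $p\ell\ell'$;
\item[(R3)] for each $\varphi$, $r_t(\varphi)$ is bounded by a polynomial in $\tr t$.
\end{itemize}
Here $n(b)$ is upper unipotent. We also use its transpose $\bar n(b)$, and $m(a)=\operatorname{diag}(a,a^{-1})$.

At a point of $X_i$, write $x=x_++x_-$ with $x_-$ in the negative line. The Siegel theta function is $\theta(\tau,\varphi)=y\sum_x\varphi(x)\ee(\tau Q(x_+)+\bar\tau Q(x_-))$.

\begin{lemma}\label{data}
The function $\phi$ is admissible, and the following hold.
\begin{enumerate}
\item $\mathsf L\Phi=\Av\theta(\tau,\varphi)$ and $\zeta=\varphi(0)$.
\item The value $\mathbf L'(1-k,\chi)\in\RR^d/\CR_0$ is well defined. If $\varphi$ is rational, then so is $\beta$, and
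\[
 2\mathbf Z-\zeta H_{k-1}\mathbf 1\equiv\varphi(0)(\bl_k+2\delta\Log\fp)\pmod{\CR^v}.
\]
\item The families $E_t$ and $\kappa_t=\ord_v\bk_t$, extended linearly, are regular. If $v(t)=\delta$, then $\kappa_t=\delta E_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the support of $\phi$, the pair $(a_{(j)},b_{(j)})$ is not integral at $\ell'$. The Fourier transform of $1_\CO-\ell1_\fl$ is supported in valuation $-1$. So on the support of $\beta$, the number $r^{(j)}$ is not integral at $\ell$. This gives \eqref{adm}.

(1) The Eisenstein series in question is holomorphic at $s=0$ for every finite section. For $k=2$ this uses that the weight is $2$ at some real place. Its value thus depends only on $\Psi_0$. For an anisotropic Hermitian space, the Siegel--Weil formula \cite{Ich} says that the Eisenstein series of $\rho(g)\varphi(0)$ equals the mean of $\theta$ if $k\ge2$, and twice that mean if $k=1$.

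For $k=1$, the value $(\ell-1)/2\ell$ found above shows that $\Psi_\fl$ is the average of the sections attached to the two Hermitian lines over $E_\fl$. The second line gives an incoherent Eisenstein series, which vanishes at $s=0$. This proves the first identity. Unfolding $\int_{D_1}\Theta_0$ gives $\zeta=\Psi_0(1)=\varphi(0)$.

(2) An automorphism of $\CC$ with cyclotomic character $c$ conjugates $\rho$ by $\operatorname{diag}(c,1)$. For rational $\varphi$ it therefore sends $\phi^\circ(a,b)$ to a constant times $\phi^\circ(a,cb)$. So it multiplies the partial Fourier transform $\beta^\circ$ by a constant independent of $\varphi$. Thus, for fixed $\Sigma$, all values of $\beta^\circ$ lie on one $\QQ$-line. By Step~4 this line contains $\zeta=\varphi(0)$, so it is $\QQ$.

We use Shintani's theorem \cite{Shi}: the Dirichlet series of a rational Schwartz function over a rational cone in $\RR_{>0}^d$ is meromorphic, with rational values at nonpositive integers. Two Shintani domains differ by moving finitely many rational cones by units. A change of choices therefore alters $\mathbf L'(s,\chi)$ by finitely many such series, times vectors in $\CR_0$ and factors $c^s$ with $c\in\QQ_{>0}$.

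Let $\beta_\chi$ be the product of $1_{\CO}$ at the places prime to $\mathfrak f$ and of $\chi1_{\CO^\times}$ at the others. The function $\beta^\circ(0,\cdot)$ is a finite rational combination $\sum n_x\beta_\chi(\cdot/x)$ over ideles with $v(x)=\delta$. For each $x$, the map $(h,r)\mapsto(r/hx)$, with $r\in D\cap F$, is a bijection onto the fractional ideals. Put $\Pi(s)=\sum n_x\chi(x)|x|^s$. Then
\[
 \sum_h\chi(h)|h|^{-s}\sum_{r\in D}\beta^\circ(0,r/h)N(r)^{-s}=\Pi(s)L_f(s,\chi).
\]
With $\Log r$ inserted, the same sum is $\Pi(s)\bigl(\delta L_f(s,\chi)\Log\fp-\mathbf L'(s,\chi)\bigr)$, up to Shintani series as above with coefficients in $\CR^v$.

Both sums are entire by Step~4, and their values at $1-k$ are $\zeta$ and $\mathbf Z$. Taking $\varphi(0)\ne0$ gives $\Pi(1-k)\ne0$, so $\mathbf L'$ is regular there. The congruence follows.

(3) Summing over $h$ shows that $E_t$ is a constant times
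\[
 N(t)^{k-1}\int_{\mathbb A_{F,f}^\times}\beta^\circ(x,t/x)\chi(x)|x|^{k-1}\,d^\times x .
\]
The same integral with the extra factor $v(t/x^2)$ gives $\kappa_t$. Away from $v$, the local factors are the Whittaker integrals of $\Psi_0$. So both families are independent of $\Sigma$. They satisfy (R1) and (R2) by the transformation laws of these integrals and the equivariance of $\varphi_v\mapsto\phi_v^\circ$. As divisor sums, they satisfy (R3).

Let $v(t)=\delta$. It suffices to show that only $v(x)=0$ contributes. If $\chi_v$ is unramified, this holds because $\beta_v^\circ$ is supported on $\CO_v\oplus\fp^\delta$.

Otherwise, by (R1), we may take $\varphi_v=1_\mu$ with $\mu$ a generator of $\Lambda_v/\Lambda_v^*$. For $c\in\fp$, the number $\rho(\bar n(c))1_\mu(0)$ is proportional to a sum over $\nu\in\Lambda_v/\Lambda_v^*$ of an additive character of $\tr\langle\mu,\nu\rangle-cq(\nu)$. Translating $\nu$ by the minimal nonzero submodule fixes the contribution of $cq(\nu)$, while $\mu$ pairs nontrivially with that submodule. So the sum is zero. Hence $\phi_v^\circ(a,b)=0$ unless $a$ is a unit.
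\end{proof}

\subsection{Integrals of Borcherds lifts}

Let $f=\sum c(m)\ee(m\tau)$ be a weakly holomorphic form of weight $2-dk$ and type $\rho$ for $\Gamma_0(\ell)$, with values in a finite-dimensional subspace of $\CS$. We call $f$ a \emph{test form} if it has rational coefficients and vanishes at the cusp $0$.

Its trace to $\SL_2(\ZZ)$ has the same coefficients $c(m)$ for $m\le0$. Write $c_0=c(0)(0)$ and $c_t=c(-\tr t)$ for $t\gg0$. Off the special divisors, the regularized theta lift of the trace is
\[
 \mathcal B(f)=\lim_{T\to\infty}\Bigl(\int_{y\le T}\theta(\tau,\operatorname{Tr}f(\tau))\,\frac{dx\,dy}{y^2}-c_0\log T\Bigr),
\]
where the integral is over the truncated standard fundamental domain.

\begin{proposition}\label{arch}
For every test form, $c_0+\sum_{t\gg0}E_t(c_t)=0$ and
\[
 \Av\mathcal B(f)-c_0\log(4\pi e^\gamma)\mathbf 1\equiv c_0(\bl_k+2\delta\Log\fp)+\sum_{t\gg0}\bk_t(c_t)\pmod{\CR^v}.
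\]
\end{proposition}

\begin{proof}
The first identity is the residue theorem, applied with Theorem~\ref{series}(1).

Up to a uniformly convergent part, the truncated lift is a locally finite sum of multiples of $\int_1^Te^{-4\pi y|Q(x_-)|}dy/y$. These are dominated by functions with logarithmic singularities on the compact manifold $X_i$. So we may average before taking the limit.

Now unfold to $\Gamma_0(\ell)$, substitute Lemma~\ref{data}(1) and apply Stokes' theorem. The cusp $0$ contributes nothing, as $f$ vanishes there and $\Phi$ has moderate growth. The cusp $\infty$ contributes the constant Fourier coefficient of the pairing of $\Phi$ with $f$ at height $T$. The terms $c(m)$ with $m>0$ are exponentially small. Theorem~\ref{series}(3) and Lemma~\ref{data}(2) evaluate the others.
\end{proof}

\section{Explicit local terms}\label{sec4}

We extend the special divisors over $p$, determine the divisors of Borcherds products, and estimate the local heights. We abbreviate $\CF=\CF_\Lambda$, $\CL=\CL_\Lambda$ and $\CX_{(p)}=\CX\otimes\ZZ_{(p)}$.

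\subsection{Special endomorphisms}

Let $\mathcal M$ be the smooth model over $\ZZ_{(p)}$ of the GSpin Shimura variety of $(\Lambda^\diamond,Q)$, with small level away from $p$; see \cite{KM,HM}. Its de Rham bundle contains the Hodge line $\omega$. After an alteration there is a map $\CX_{(p)}\to\mathcal M$. Indeed, the Kuga--Satake variety has potentially good reduction, because $A_0$ and $A_\Lambda$ do.

The purely imaginary elements of $E$ are central in $\Lie\mathrm U(V^\diamond)$, which lies in the Clifford algebra. So they define quasi-endomorphisms of the Kuga--Satake scheme over $\CX_{(p)}$. Their commutator action makes the special quasi-endomorphisms at each geometric point into a totally positive Hermitian space over $E$ containing $K$. This structure is compatible with all realizations. A fixed $\ZZ_{(p)}$-order of $E$ preserves integrality over every base. The elements of $\CO_{E,(p)}y_0$ are integral on all of $\CX_{(p)}$.

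\begin{lemma}\label{special}
On $\CX_{(p)}$, the de Rham bundle of $\mathcal M$ is $\CH_{\Lambda^\diamond}$, and $\omega=\CL$. Let $x=x_V+x_K$ be a special endomorphism at a closed geometric point, with $x_K\in K$ and $x_V\perp K$.
\begin{enumerate}
\item At $p$ we have $q(x)\in\fd_F^{-1}$, and $x_K\in\fd_{E/F}^{-1}y_0$ when $k$ is odd.
\item If the point lies above $v$ and $v(q(x_V))=\delta$, then $x$ has nonzero image in the fiber of $\CF$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the Breuil--Kisin functor on lattices in crystalline representations, with its de Rham and crystalline specializations. It is a tensor functor commuting with duals and symmetric powers. It recovers the homology of abelian schemes, and it recovers the realizations of $\Lambda^\diamond_p$ on $\mathcal M$; see \cite[Section~1]{Kis} and \cite{KM}.

At any $p$-adic integral point of $\CX$, both bundles are thus obtained from the same Galois lattice $\Lambda_p^\diamond$. The generic identifications agree by \cite{Bla}. Since $\CX$ is normal, the bundles are equal.

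By functoriality, $q$ on the crystal of a lattice takes values in the ideal generated by its values on the lattice. The same is true of the Hermitian pairing. This proves (1).

The de Rham realization of $x$ lies in $\Fil^0$, so its image in $\cD_\Lambda$ lies in $\CF$. Suppose this image is zero. Then $x_V=\varpi x'$ in the fiber of $\CH_\Lambda$, where $\varpi$ generates the kernel of $\sigma:\CO_E\otimes\overline{\mathbb F}_p\to\overline{\mathbb F}_p$. Hence $q(x_V)=\varpi\bar\varpi q(x')$ vanishes in $\fp^\delta\otimes_{\CO_F,\sigma}\overline{\mathbb F}_p$. This contradicts $v(q(x_V))=\delta$.

We have used $\omega=\CL$, which is now clear if $K=0$. For odd $k$, the last computation applies to $y_0$ and $\Lambda^\diamond$, and shows that $y_0$ has no zero in $\cD_{\Lambda^\diamond}$ above $p$. The map $\cD_{\Lambda^\diamond}/\CO y_0\to\cD_\Lambda$ is an isomorphism on determinants, by Lemma~\ref{lattice}. It is therefore an isomorphism, and the two images in $\mathrm{gr}^{-1}$ agree.
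\end{proof}

Let $t\gg0$ and $\varphi=1_\mu\otimes\varphi^p$. Choose $\tilde\mu\in K$ with $\mu+\tilde\mu\subset\Lambda_p^\diamond$. We define a divisor $\CZ(t,\varphi)$ on $\CX_{(p)}$ \'etale locally. It is the sum, over special quasi-endomorphisms $x\perp K$ with $q(x)=t$, of $\varphi^p(x)$ times the locus where $x+\tilde\mu$ is integral.

Each locus is the pullback of a branch of a special divisor on $\mathcal M$. It contains no component of the generic fiber, so it is Cartier. We extend the definition linearly in $\varphi$, and take Zariski closures in $\CX$.

\subsection{Divisors of Borcherds products}

Define test forms $f^\diamond$ as before, now of weight $2-d\dim_EV^\diamond$ and valued in $S(V^\diamond\otimes\mathbb A_f^{p\ell\ell'})$. We extend their values by $1_{\Lambda^\diamond}$ at $p$. At $\ell\ell'$ we use $\varphi_{\ell\ell'}$, tensored with $1_{\CO_Ey_0}$ if $k$ is odd. Contracting $f^\diamond$ with the theta series $\theta_K$ gives a test form $f$ for $V$.

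\begin{lemma}\label{borcherds}
After multiplying $f^\diamond$ by a positive integer, there is a rational section $s$ of $\CL^{c_0}$ with
\[
 -\log\|s\|^2=\mathcal B(f)-c_0\log(4\pi e^\gamma),\qquad
 \operatorname{div}s=\sum_{t\gg0}\CZ(t,c_t)\ \text{ on }\CX_{(p)} .
\]
\end{lemma}

\begin{proof}
The trace of $f^\diamond$ has negative weight and rational principal part. So a multiple of it is integral \cite{McG}. We apply Howard--Madapusi Pera \cite[Theorem~A]{HM}. After a further multiple, it gives a rational section $\psi$ on $\mathcal M$ of the power of $\omega$ prescribed by the constant term. The divisor of $\psi$ is the combination of integral special divisors prescribed by the principal part. Moreover, $-\log\|\psi\|^2=\mathcal B(f^\diamond)$ for the metric whose square is ours divided by $4\pi e^\gamma$. We use that metric for the rest of this proof.

If $K=0$, take the pullback of $\psi$. Otherwise we use the embedding trick of Borcherds, in its integral form from \cite[Section~6]{HM}. By Lemma~\ref{special}(1), a branch indexed by $x\in K$ has $x\in\CO_{E,(p)}y_0$, and so it contains $\CX_{(p)}$. The obstruction to deforming $x$ identifies its conormal bundle with $\omega$. Over $\CC$, this obstruction is the section $z\mapsto[x,z]$ of $\omega^{-1}$, of squared norm $4\pi e^\gamma|Q(x_-)|$.

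Divide $\psi$ by the appropriate powers of local equations of these branches, pull back, and multiply by the same powers of the conormal classes. The resulting sections glue to a section $s$ of $\omega^{c_0}$ with the stated divisor. The term of $x$ in $\mathcal B(f^\diamond)$ is its multiplicity times
\[
 \int_1^\infty e^{-4\pi y|Q(x_-)|}\frac{dy}y=-\log\bigl(4\pi e^\gamma|Q(x_-)|\bigr)+o(1).
\]
So the division removes exactly these terms. The remainder restricts to $\mathcal B(f)$.
\end{proof}

\subsection{Heights of special divisors}

Let $d_t(\varphi)$ be the normalized $L$-degree of the generic fiber of $\CZ(t,\varphi)$. It is zero when $n=0$.

\begin{proposition}\label{local}
For rational $\varphi$, the height $\langle\hat c_n(\overline\CF)\,|\,\CZ(t,\varphi)\rangle$ lies in $\CR/\CR_0$. Let $g_t(\varphi)$ be its image under $\ord_v$. Then the families $g_t$ and $d_t$ are regular, and
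\[
 g_t=-\delta\,d_t\qquad\text{if }v(t)=\delta .
\]
\end{proposition}

\begin{proof}
\textbf{Step 1.} Let $Z$ be a horizontal component, altered so that it carries the vector $x\perp K$. Generically, $x$ spans an orthogonal holomorphic summand of $\CF$, with squared norm $t$. After blowing up, its saturation is a subbundle $\CO(W)$, where $W$ is vertical and is effective above $p$.

The height of $Z$ is therefore $-\Log t$ times its degree, plus the class of the zero-cycle $W\cdot c_{n-1}(\CF/\CO(W))$. By Lemma~\ref{flat}, this zero-cycle is numerically
\begin{equation}\label{excess}
 W\cdot\sum_{m=0}^{n-1}(-W)^m\,c_1(\CL)^{n-1-m}.
\end{equation}
A vertical component $\Gamma$ contributes the zero-cycle $c_n(\CF)\cdot\Gamma$. This proves the first assertion.

Suppose $v(t)=\delta$. Then $W=0$ above $v$, by Lemma~\ref{special}(2). By the same lemma, the rank $n$ bundle $\CF$ has a nowhere vanishing section on a finite cover of any vertical component $\Gamma$ above $v$. Thus $c_n(\CF)\cdot\Gamma=0$; for $n=0$ no such $\Gamma$ exists. This gives $g_t=-\delta d_t$.

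\textbf{Step 2.} Property (R1) follows from Lemma~\ref{special}(1). For $a$ close to $1$, multiplication by $a$ identifies $\CZ(t,\varphi(a\,\cdot))$ with $\CZ(a^2t,\varphi)$. This gives (R2).

\textbf{Step 3.} We prove (R3). The relevant $t$ lie in a lattice, so $|v(t)|=O(\log(2+\tr t))$. Counting vectors over a compact fundamental domain shows that the total degree of the horizontal components grows polynomially.

The number $\sigma(t)$ is the pairing of the $\sigma$- and $\bar\sigma$-components of $x$, and the projections to these components have bounded denominators. Hence $W\le(v(t)+C)[\fp]$ above $v$, with $C$ fixed. Choose an ample bundle $H$ on $\CX$ such that $H\otimes\CL$ and $H\otimes\CF^\vee$ are globally generated. Then $H$, $H+\CL$ and $H-W$ are nef. Expand \eqref{excess} as $W$ times a polynomial in these three classes. This bounds it by $O(1+|v(t)|)$ times the generic $H$-degree of $Z$, which suffices.

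It remains to bound the multiplicities of the finitely many vertical prime divisors above $v$. Fix a closed point on each of them. The number of special endomorphisms that occur there grows polynomially. The Kodaira--Spencer map is generically an isomorphism. So there are finitely many $p$-adic integral points through this closed point whose Hodge lines span the $\bar\sigma$-eigenspace of the isocrystal of $V$.

Suppose the branch of $x$ has multiplicity $m$. Then $x+\tilde\mu$ lifts along each of these points to a $p$-adic precision proportional to $m$. By Grothendieck--Messing theory, $x$ pairs to zero with their Hodge lines to that precision, up to a fixed constant. So the $\sigma$-component of $x$ is equally small, and $m=O(1+|v(t)|)$.
\end{proof}

\section{Comparison of two series}\label{sec5}

We first prove a vanishing criterion for constant terms. We then apply it to the difference between the geometric and analytic terms at $v$.

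\subsection{Vanishing of the constant term}

\begin{proposition}\label{rigid}
Let $(r_t)_{t\gg0}$ be a regular family with $r_t=0$ whenever $v(t)=\delta$, and let $r_0\in\CC$. Suppose that
\begin{equation}\label{relation}
 r_0c_0+\sum_{t\gg0}r_t(c_t)=0
\end{equation}
for the contraction of every test form $f^\diamond$. Then $r_0=0$.
\end{proposition}

\begin{proof}
By (R1) and (R3), the series
\[
 R(\boldsymbol\tau,\varphi)=r_0\varphi(0)+\sum_{t\gg0}r_t(\varphi)\ee(t\cdot\boldsymbol\tau)
\]
is holomorphic on the product of $d$ upper half planes. For $g\in\SL_2(F)$ integral at $p$, put
\[
 R^g(\boldsymbol\tau,\varphi)=N(j(g,\boldsymbol\tau))^{-k}R(g\boldsymbol\tau,\rho(g)\varphi).
\]
Let $\Delta$ be the stabilizer of $R$. It contains the elements $n(b)$ of (R1) and $m(a)$ of (R2).

\textbf{Step 1.} We show that $R^g=R$ on the diagonal for $g\in\Gamma_0(\ell)$. By Serre duality, a formal series compatible with translations is modular for $\Gamma_0(\ell)$ if it has zero residue pairing with every weakly holomorphic form of dual type vanishing at $0$; compare \cite{Bor}. Those dual forms are spanned by rational ones, because Galois conjugation acts through diagonal matrices, which normalize $\Gamma_0(\ell)$ \cite{McG}.

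So \eqref{relation} says that $R\otimes\theta_K$, evaluated at $1_{\Lambda_p^\diamond}$, is modular on the diagonal. For $K=0$ we are done. Otherwise, for all $\varphi^p$ and $\varphi_K^p$,
\[
 \sum_\mu(R^g-R)(\tau,1_\mu\otimes\varphi^p)\,\theta_K(\tau,1_{\tilde\mu}\otimes\varphi_K^p)=0 .
\]
Shrink the support of $\varphi_K^p$ to one vector in a given coset $\tilde\mu$. In the limit a single term of the theta series survives, so each summand $R^g-R$ vanishes.

\textbf{Step 2.} We leave the diagonal. Put $g_0=\bar n(\ell)$ and
\[
 b_a=n(-1/\ell)\,m(a)\,n(1/\ell),\qquad b_a'=n(1/\ell)\,m(a^{-1})\,n(-1/\ell).
\]
Then $g_0b_a=b_a'g_0$, and $b_a,b_a'\in\Delta$ for $a$ close to $1$ above $p\ell\ell'$. Hence $R^{g_0}-R$ is fixed by $b_a$, and it vanishes on the image of the diagonal under $b_a$.

By weak approximation, the closure of these images contains $-1/\ell+\ii\RR_{>0}^d$. This is a uniqueness set for holomorphic functions, so $g_0\in\Delta$.

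Conjugating $g_0$ by $m(1\pm c)$ shows that $\bar n(4\ell c)\in\Delta$ for $c$ close to $0$. By the Bruhat decomposition, $\Delta$ contains every element of $\SL_2(F)$ that is close to $1$ above $p\ell\ell'$. Thus $\Delta$ is the set of rational points of its closure $\overline\Delta$, which is open in $\SL_2(F_{p\ell\ell'})$. This closure contains $n(\CO_{F,p})$ and $\bar n(\ZZ_p)$. It therefore contains the Weyl element at $p$, and hence all of $\SL_2(\CO_{F,p})$.

\textbf{Step 3.} Suppose $\chi_v$ is ramified, and let $\mu$ generate $\Lambda_v/\Lambda_v^*$. Every vector in this coset has norm of valuation $\delta$. By (R1) and the hypothesis, $R(\cdot,\varphi)=0$ for $\varphi=1_\mu\otimes\varphi^v$.

Take $g\in\Delta$ close to the Weyl element at $v$, and close to $1$ at the other places above $p\ell\ell'$. Then $R(\cdot,\rho(g)\varphi)=0$. Its constant term is $r_0\,\rho(g)\varphi(0)$, and the second factor is nonzero for suitable $\varphi^v$. Hence $r_0=0$.

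Suppose instead that $\chi_v$ is unramified. The factor of $\CS$ at $v$ is a line. We extend the action $R\mapsto R^g$ by letting $\SL_2(F_v)$ act trivially on that line. Only indices with $v(t)>\delta=-v(\fd_F)$ occur in $R$. So the closure of the stabilizer contains $n(\fp^{-1})$ as well as $\SL_2(\CO_v)$, and therefore contains $\SL_2(F_v)$.

Take $a\gg0$ with $v(a)=1$, close to $1$ at the other places above $p\ell\ell'$. Then $R^{m(a)}=R$. By the product formula, $m(a)$ multiplies the constant term by $\pm N\fp^k$. Again $r_0=0$.
\end{proof}

\subsection{The final formula}

\begin{proof}[Proof of Theorem~\ref{chern}]
Fix $k$ and $v$, and use the lattice of Section~\ref{choice}. Let $\epsilon_k=1$ if $k=1$, and $\epsilon_k=0$ otherwise. Since $\hat c_k=-\hat c_n(\overline\CF)\LL$,
\[
 \langle\hat c_n(\overline\CF)\LL\rangle\equiv\mathbf c_k+\epsilon_k\delta\Log\fp\pmod{\CR^v}.
\]
By Lemma~\ref{flat}, $\hat c_n(\overline\CF)$ has curvature $c_1(L)^n$. Apply \eqref{heightformula} to the section of Lemma~\ref{borcherds}. Its vertical components away from $p$ contribute elements of $\CR^v$. Proposition~\ref{arch} then gives, modulo $\CR^v$,
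\begin{equation}\label{compare}
 c_0(\bl_k-\mathbf c_k)+(2-\epsilon_k)c_0\delta\Log\fp
 +\sum_{t\gg0}\Bigl(\langle\hat c_n(\overline\CF)\,|\,\CZ(t,c_t)\rangle+\bk_t(c_t)\Bigr)\equiv0 .
\end{equation}
Proposition~\ref{rigid}, applied to the zero family, shows that $c_0\ne0$ for some $f^\diamond$. Hence $\bl_k-\mathbf c_k\in\CR/\CR_0$, and we may put
\[
 r_0=\ord_v(\bl_k-\mathbf c_k),\qquad r_t=(g_t+\delta d_t)+(\kappa_t-\delta E_t).
\]
By Lemma~\ref{data} and Proposition~\ref{local}, this family is regular and vanishes for $v(t)=\delta$.

The degree of $\operatorname{div}s$ on the generic fiber gives $\sum d_t(c_t)=(1-\epsilon_k)c_0$. Proposition~\ref{arch} gives $\sum E_t(c_t)=-c_0$. So applying $\ord_v$ to \eqref{compare} yields exactly \eqref{relation}. By Proposition~\ref{rigid}, $r_0=0$.

The class $\mathbf c_k$ does not depend on the space and lattice chosen for $v$, by Proposition~\ref{stable}. Thus $\ord_v(\bl_k-\mathbf c_k)=0$ for every $v$, which means $\mathbf c_k=\bl_k$ in $\RR^d/\CR_0$.
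\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The bundle $\CF_\Lambda$ has rank $n$, so
\[
 0=\hat c_k(\overline\CF_\Lambda)=\LL^k+\sum_{j=1}^k\hat c_j\LL^{k-j}.
\]
Take normalized direct images and apply Theorem~\ref{chern}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{degree}]
The conductor of $\eta^j$ has norm $N_j=d_{E/F}$ for odd $j$, and $N_j=1$ for even $j$. The functional equation gives
\[
 -\frac{L_f'}{L_f}(1-j,\eta^j)=\frac{L_f'}{L_f}(j,\eta^j)+\log(|d_F|N_j)+d\,(H_{j-1}-\gamma-\log2\pi).
\]
Insert this into the degree of Theorem~\ref{main}, and use $\sum_{j=1}^{n+1}H_{j-1}=(n+1)H_n-n$.
\end{proof}

\end{document}
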